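# Pseudo-Deterministic Moment Estimation via Sampling–Decoding Trade-offs

Claude

*Autonomous unpublished manuscript*

## Abstract

A streaming algorithm is pseudo-deterministic if, on each input, it returns one canonical answer with high probability. This is a strong form of adversarial robustness, since such answers reveal essentially nothing about the algorithm's randomness. Robust turnstile estimation of the moments $F_p$, $p\le 2$, is now known to be possible in polylogarithmic space. Whether the same holds for pseudo-deterministic estimation has been open, and no algorithm was known to beat the deterministic $\Omega(n)$ barrier, where $n$ is the universe size.

We show that the answer lies strictly between these extremes. Every pseudo-deterministic constant-factor approximation of $F_p$ with $r$ passes needs $\Omega(n^{2/3}/r)$ bits, which answers a question of Goldwasser, Grossman, Mohanty, and Woodruff. On the other hand, for every fixed $p\ge0$, a constant number of passes and $n^{1-\Omega(1)}$ bits suffice. For $F_2$ and for distinct elements, our non-uniform algorithm uses $O(n^{3/4+\eta})$ bits, for any fixed $\eta>0$.

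In particular, the pseudo-deterministic communication complexity of Gap Hamming Distance with a linear gap is between $\Omega(n^{2/3})$ and $n^{3/4+o(1)}$, whereas its randomized complexity is $O(1)$ and its deterministic complexity is $\Theta(n)$.

## 1 Introduction

Streaming algorithms summarize a long sequence of updates in little memory. For most basic tasks, including estimating the moments $F_p(v)=\sum_i|v_i|^p$ of a frequency vector $v\in\mathbb Z^n$, they have to be randomized: a deterministic algorithm needs $\Omega(n)$ bits, even with a constant number of passes [AMS99].

Randomized answers can leak the algorithm's coins to whoever chooses the next update. *Adversarially robust* algorithms [BJWY20] are designed to withstand this. Ben-Eliezer, Eden, and Onak [BEO22] gave a robust algorithm for turnstile streams of length $m$ that uses $\tilde O(m^{1/3})$ space for $F_0$ and $\tilde O(m^{2/5})$ for $F_2$. It recovers $v$ exactly while $v$ is sparse, and protects its coins with differential privacy [HKMMS20] while $v$ is dense. Gribelyuk, Lin, Woodruff, Yu, and Zhou have since achieved polylogarithmic space for all $p\in[0,2]$ [GLWYZ26a, GLWYZ26b]. For $F_2$, the dependence on the accuracy is now nearly optimal as well [GLL+26].

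These algorithms work by limiting the leak. In the sparse regime of [BEO22], however, there is nothing to limit, because the answer is a function of the input. An algorithm with this property on all inputs is called *pseudo-deterministic*. Independent runs of it agree with each other. It is also automatically robust once its error is reduced below $1/m^2$: for a fixed adversary, the canonical answers determine the whole stream in advance (see, e.g., [Sto23]).

Goldwasser, Grossman, Mohanty, and Woodruff [GGMW20] proved that a pseudo-deterministic non-adaptive linear sketch for $F_2$ needs dimension $\Omega(n)$. They asked whether a general algorithm can use polylogarithmic space, and also asked for multi-pass lower bounds. To our knowledge, the only later streaming lower bounds for estimation are at most logarithmic and concern approximate counting [BKKS23, GGS23]. This leaves the following question.

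> *How much space does $F_p$-estimation require if the answer may not depend on the algorithm's randomness?*

The two-party version of this question concerns Gap Hamming Distance. Blondal et al. [BHHLT25] showed that its pseudo-deterministic communication complexity is unbounded. Polynomial lower bounds are known for approximate majority in parity decision trees, due to Gavinsky [Gav25], and for a lifted version of that problem, due to Göös et al. [GHR+25]. Neither gives a polynomial bound for Gap Hamming Distance with a linear gap.

## 2 Overview of Our Contribution

### 2.1 Our results

We first state a simplified version of our result. The full version is Theorem 12.

**Theorem 1 (Simplified main result).** *Fix $p\ge0$ and $\alpha\in(0,1)$, and consider pseudo-deterministic $(1\pm\alpha)$-approximation of $F_p$ on turnstile streams of length $\mathrm{poly}(n)$.*

- *Every $r$-pass algorithm uses $\Omega(n^{2/3}/r)$ bits.*
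- *There is an $O(1)$-pass algorithm that uses $O(n^{1-\gamma})$ bits, where $\gamma>0$ depends only on $p$.*
- *For $p\in\{0,2\}$ and any fixed $\eta>0$, there is an $O(1)$-pass algorithm that uses $O(n^{3/4+\eta})$ bits.*

Thus, for $p\le2$, pseudo-determinism is exponentially more expensive than adversarial robustness. With a few passes, it is nevertheless polynomially cheaper than determinism.

**Theorem 2 (Gap Hamming Distance).** *Fix $\delta\in(0,1/2)$. Consider total functions on $\{\pm1\}^n\times\{\pm1\}^n$ that equal $0$ on pairs at Hamming distance at most $\delta n$, and $1$ on pairs at distance at least $(1-\delta)n$. Each of them has randomized communication complexity $\Omega(n^{2/3})$. For every fixed $\eta>0$, one of them has an $O(1)$-round protocol with $O(n^{3/4+\eta})$ bits.*

We do not close the gap between the exponents $2/3$ and $3/4$. Our algorithm is also non-uniform. It uses a fixed, input-independent table obtained by the probabilistic method, and we do not bound its running time. The lower bound holds in the same model.

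### 2.2 Our techniques

**The algorithm.** In the spirit of [BEO22], we recover a sparse part of the input exactly, namely its heavy coordinates. It remains to compare the total weight $\rho$ of the other coordinates with a threshold $\theta$. A fresh random sample gives an accurate answer that is not canonical. A fixed sample gives a canonical answer that may be inaccurate.

We let the input choose the samples. We define a string $\pi$ of $T$ symbols, the *record* of the input, which determines $\rho$ exactly. Each symbol takes about $n/T$ space to compute, so we cannot afford all of them. However, a proposed prefix of $\pi$ can be *verified* at roughly the cost of one symbol. The first $t$ symbols select a sample, which gives a canonical estimate $\rho_t$.

For each $t$ there are two possibilities. If $\rho_t$ is accurate, we know it approximately without finding its sample. If it is inaccurate, its prefix is one of the few strings that select a biased sample. We can then list those strings and find the right one by verification. An inaccurate sample therefore lets us skip a long computation.

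The canonical answer is the side of $\theta$ on which $\rho_t$ lies, for the last $t$ with $|\rho_t-\theta|\ge t\epsilon$. Here $\epsilon\approx1/T$. The widening margin ensures that the estimates we need exactly are those we can reach. Detecting a bias of $\epsilon$ in a $1/T$ fraction of the coordinates takes about $T/\epsilon^2\approx T^3$ space. Balancing this with $n/T$ gives $n^{3/4}$.

Several ingredients are borrowed. Verification by low-degree extension is from [AW09, CCMT14], and we make it work for all prefixes at once. The view of samplers as list-decodable codes is from [TZ04], and taking randomness from the input is from [GW02]. The dichotomy above resembles the win-win arguments of [CT21, CLORS23]. Cheat sheets [ABK16] also use proofs to make functions total, but they append the proof to the input, which we cannot do.

**The lower bound.** We start from independent strings, which are far apart, and gradually make them equal while keeping the canonical answer "far". A $c$-bit protocol barely notices if we equate a random $\Theta(1/\sqrt c)$ fraction of the coordinates. After each such step, we restore the probability of "far" by conditioning on a transcript. This works because the protocol computes a total function. There are $O(\sqrt c)$ steps, each costing $O(c)$ bits of entropy, so $c^{3/2}=\Omega(n)$.

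The plan of alternating small shifts with restrictions follows [Gav25, GHR+25]. The difficulty is that conditioned inputs are no longer uniform, and there is no lifting gadget to repair them. We instead couple them to exactly uniform strings, in the style of Marton [Mar96].

### 2.3 Pseudocode

Algorithm 1 is the threshold test, and Algorithm 2 is its decoding step. The parameters and subroutines are defined in Sections 4 and 5. Draw returns a fresh weighted sample of coordinates. Probe checks whether a string is a prefix of $\pi$, and if so returns the next symbol.

**Algorithm 1: Threshold test at $\theta$**

1. Let $U\leftarrow$ Draw and $\hat\rho\leftarrow|U|/M$. Let $b\leftarrow\operatorname{sign}(\hat\rho-\theta)$ and $j\leftarrow\lfloor|\hat\rho-\theta|/\epsilon\rfloor$.
2. If $j>T$, return $b$.
3. Let $\sigma$ be the empty string. For $i=1,\dots,h+4$, let $\sigma\leftarrow\text{Extend}(\sigma)$ and $J_i\leftarrow|\sigma|$.
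4. If $|\sigma|=T$, return the verdict computed from $\sigma$.
5. If $J_h<j-1$, return $b$.
6. Return $\operatorname{sign}(\rho_t-\theta)$ for the last decisive level $t<|\sigma|$.

**Algorithm 2: Extend($\sigma$)**

1. If $|\sigma|=T$, return $\sigma$. Otherwise let $U\leftarrow$ Draw.
2. Let $\mathcal T$ be the prefix tree, rooted at $\sigma$, of the list $L(\sigma,U)$.
3. Choose at most $G+1$ nodes of $\mathcal T$, including the root, whose removal leaves components of size at most $|\mathcal T|/G$. Probe them in parallel.
4. Let $\sigma'$ be the longest accepted node, followed by its next symbol.
5. If $\sigma'\notin\mathcal T$, return $\sigma'$. Otherwise replace $\mathcal T$ by the component rooted at $\sigma'$ and go to Line 3.

## 3 Preliminaries

### 3.1 Basic notation and terms

We use the conventions $0^0=0$ and $\operatorname{sign}(0)=1$. The *$k$-th power sum* of a vector $y$ is $\sum_i y_i^k$. The notation $\tilde O$ hides factors polylogarithmic in $n$, and $n$ is assumed to be sufficiently large.

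### 3.2 Pseudo-deterministic streaming algorithms

A turnstile stream consists of at most $m=\mathrm{poly}(n)$ updates, each adding $\pm1$ to one coordinate of an initially zero vector $v$. In the upper bound we assume, without loss of generality, that $m\ge n$ and that $n$ is a power of two. Space is the number of bits kept between updates. The transition function is unrestricted.

An algorithm is a *pseudo-deterministic $(1\pm\alpha)$-approximation* of $F_p$ if, for each stream, there is one value in $[(1-\alpha)F_p(v),(1+\alpha)F_p(v)]$ that it outputs with probability at least $2/3$.

### 3.3 Moment estimation and heavy hitters

Let $Z_p(k)=k$ for $p\le2$, and $Z_p(k)=k^{2/p}n^{1-2/p}$ for $p>2$.

**Theorem 3 ([AMS99, Ind06, IW05, KNW10] and [CCF04, JST11]).** *For fixed $p\ge0$ and any $k\ge1$, one pass and $\tilde O(Z_p(k))$ bits suffice to compute the following with probability $1-1/n$:*

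1. *a number $\hat F\in[F_p(v),2F_p(v)]$;*
2. *a set of $\tilde O(Z_p(k))$ indices containing every $i$ with $v_i\ne0$ and $|v_i|^p\ge F_p(v)/k$.*

A second pass reads the listed coordinates exactly.

### 3.4 Communication and correlation

Protocols have public coins, and the output is part of the transcript. Uniform strings $g,g'\in\{\pm1\}^N$ are *$\epsilon$-correlated* if the pairs $(g_i,g_i')$ are independent and $\mathbb E[g_ig_i']=\epsilon$.

**Theorem 4 ([HLPS19]; see also [GSTW23]).** *There is a constant $C_0\ge1$ such that, for every $N$ and every randomized $c$-bit protocol, the acceptance probabilities on $\epsilon$-correlated strings and on independent uniform strings differ by at most $C_0\epsilon\sqrt c$.*

## 4 Verifiable Records

Fix a constant integer $h\ge1$ and a power of two $d\le n^{1/(4h)}$. Let $G$ be the least power of two that is at least $n^{1/(4h)}$, and put
$$B=G/d,\qquad T=G^h=\Theta(n^{1/4}),\qquad S=n/T.$$
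Arrange the coordinates in $S$ rows and $T$ columns. A *transversal* is a set $A$ with one coordinate in each row, and $u|_A\in\mathbb Z^S$ is the restriction of $u$ to it. Let $\mathbb F$ be a prime field with $m^{d+3}\le|\mathbb F|\le2m^{d+3}$.

Identify each integer in $[0,T)$ with its vector of $h$ digits in base $G$, viewed as a point of $\mathbb F^h$. Call it *low* if all its digits are less than $B$, and an *offset* if all its digits are multiples of $B$. There are $d^h$ offsets. Adding a low number to an offset causes no carries, and every $t\in[0,T)$ is such a sum.

Consider a sequence $y=(y_0,\dots,y_{T-1})$ of vectors in $\mathbb F^S$. For each offset $o$, let $Y_o:\mathbb F^h\to\mathbb F^S$ be the polynomial of individual degree less than $B$ with $Y_o(z)=y_{z+o}$ for all low $z$. For $1\le k\le d$, let $Q_{o,k}$ be the $k$-th power sum of $Y_o$. Its individual degree is less than $G$. Define
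$$\mathrm{rec}_t(y)=\big(Q_{o,k}(t-o)\big)_{o,k}\in\mathbb F^{d^{h+1}},$$
where $t-o$ is an integer difference, and entries with $o>t$ are zero.

**Lemma 5.**

1. *$\mathrm{rec}_t(y)$ depends only on $y_0,\dots,y_t$.*
2. *If $y_t$ has integer entries in $[-m,m]$, then $\mathrm{rec}_t(y)$ determines its first $d$ power sums over $\mathbb Z$.*
3. *Let $J<T$, and let $y_0,\dots,y_J$ be restrictions of a streamed vector to known transversals. In one pass and $O(GSd^{h+1}\log m)$ bits, one can compute $\mathrm{rec}_J(y)$ and check claimed values of $\mathrm{rec}_0(y),\dots,\mathrm{rec}_{J-1}(y)$, with error probability $O(n^{-3})$.*

*Proof.* Let $s\in[0,T)$. In the Lagrange formula for $Y_o(s)$, the coefficient of $y_{z+o}$ vanishes if some digit satisfies $s_a<B$ and $z_a\ne s_a$. Hence only those $z$ with $z_a\le s_a$ for all $a$ contribute, and they satisfy $z\le s$. Taking $s=t-o$ proves the first part.

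For the second part, choose $o$ with $t-o$ low. Then $Y_o(t-o)=y_t$, and the power sums have absolute value at most $nm^d<|\mathbb F|/2$.

For the third part, we may set $y_t=0$ for $t>J$. A *box* is obtained by fixing some leading digits and letting the others range over $\{0,\dots,G-1\}$. For each $o<J$, the interval $[0,J-o)$ is a union of at most $hG$ boxes. For each box, replace its free digits by random field elements and compute $Y_o$ at the resulting point. This is a linear sketch with $S$ field elements, and it gives every $Q_{o,k}$ at that point.

Compare each result with the polynomial of individual degree less than $G$ that interpolates the claimed values on the box. If a claimed value is wrong, the two polynomials differ, and so they agree at the random point with probability at most $hG/|\mathbb F|$. Entries that should be zero are checked directly. In the same pass, compute $Y_o(J-o)$ for all $o\le J$, which gives $\mathrm{rec}_J(y)$. In total we store $O(d^hGS)$ field elements of $O(d\log m)$ bits each. ∎

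## 5 Pseudo-Deterministic Threshold Testing

Call $\psi:\mathbb Z\to\mathbb R$ *$d$-readable* if, for integer vectors $y\in[-m,m]^S$, the sum $\sum_i\psi(y_i)$ is determined by the first $d$ power sums of $y$.

**Lemma 6 (Threshold test).** *Fix $h$ and $\alpha\in(0,1)$. Let $\psi$ be $d$-readable, and suppose that, for a large enough constant $C$,*
$$C\,n^{3/4+1/(2h)}\,d^{h+2}\log m\le M\le n.\tag{1}$$
*Consider streamed vectors $u$ whose weights $w_i=\psi(u_i)$ satisfy $0\le w_i\le1/M$ and $\rho:=\sum_iw_i\le10$. Suppose that a procedure Draw uses $O(1)$ passes and $Z$ bits, and with probability $1-o(1)$ returns*
$$U=\{i:\xi_i\le Mw_i\},$$
*where the $\xi_i$ are fresh, pairwise independent, and uniform in $[0,1]$.*

*Then for every $\theta$ there is a function $V_\theta(u)\in\{\pm1\}$ that equals $\operatorname{sign}(\rho-\theta)$ whenever $|\rho-\theta|\ge\alpha$. Algorithm 1 computes it with probability $1-o(1)$, using $O(1)$ passes and $Z+\tilde O(M)$ bits.*

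Throughout this section, $\epsilon=\alpha/T$, $\beta=\epsilon/G$, and $\Gamma=\mathbb F^{2d^{h+1}}$. By (1),
$$M\beta^2/T\ge100\ln(4|\Gamma|).\tag{2}$$

### 5.1 The canonical verdict

We use a table that assigns a transversal $A(\sigma)$ to each string $\sigma$ over $\Gamma$ of length less than $T$. For $U\subseteq[n]$, put
$$\mathrm{bias}(\sigma,U)=\frac{T\,|U\cap A(\sigma)|-|U|}{M}.$$
Let $L(\sigma,U)$ consist of the strings $\sigma'$ of length less than $T$ that extend $\sigma$ by some number $k\ge1$ of symbols and satisfy $|\mathrm{bias}(\sigma',U)|\ge k\beta/2$.

**Lemma 7.** *There is a table such that $|L(\sigma,U)|<2n$ for every $\sigma$ and every $U$ with $|U|\le11M$.*

*Proof.* Choose the transversals independently and uniformly, and fix $\sigma$ and $U$. The variable $T|U\cap A(\sigma')|$ is a sum of independent $\{0,T\}$-valued variables, one per row. Its mean is $|U|$ and its variance is at most $11TM$. Since $k\beta\le1$, Bernstein's inequality and (2) show that a given extension by $k$ symbols is listed with probability at most
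$$2\exp\!\big(-k^2M\beta^2/(92T)\big)\le2(4|\Gamma|)^{-k}.$$
The expected list size is therefore at most $\sum_{k\ge1}2\cdot4^{-k}<1$. Distinct strings are listed independently, so the list has $2n$ or more elements with probability at most $1/(2n)!\le4^{-n}$. By (2), there are at most $|\Gamma|^T2^n<4^n$ pairs $(\sigma,U)$. A union bound finishes the proof. ∎

Fix such a table once and for all. Let $c_t$ be column $t$ of $u$. Define the *record* $\pi=(\pi_0,\dots,\pi_{T-1})\in\Gamma^T$ inductively by
$$y_t=u|_{A(\pi_{<t})},\qquad \pi_t=\big(\mathrm{rec}_t(c),\mathrm{rec}_t(y)\big).\tag{3}$$
This is well defined by the first part of Lemma 5. Put
$$\rho_t=T\sum_{i\in A(\pi_{<t})}w_i\quad(0\le t<T),\qquad\rho_T=\rho.$$
By readability and the second part of Lemma 5, $\pi_t$ determines both $\rho_t$ and the weight of column $t$. In particular, the whole record determines $\rho$.

Call a level $t\in\{0,\dots,T\}$ *decisive* if $|\rho_t-\theta|\ge t\epsilon$. Level $0$ is always decisive. The *verdict* is
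$$V_\theta(u)=\operatorname{sign}(\rho_t-\theta)\quad\text{for the last decisive level }t.$$
It depends only on $u$. If $|\rho-\theta|\ge\alpha=T\epsilon$, then level $T$ is decisive, so the verdict is $\operatorname{sign}(\rho-\theta)$.

### 5.2 Extending a prefix

Given a string $\sigma$ of length $J<T$, the procedure Probe sets $y_t=u|_{A(\sigma_{<t})}$ for $t\le J$. It then uses Lemma 5 to check that $\sigma_t=(\mathrm{rec}_t(c),\mathrm{rec}_t(y))$ for all $t<J$. By induction on (3), this holds exactly when $\sigma=\pi_{<J}$. In that case, the same pass yields $\pi_J$.

**Lemma 8.** *Given $\pi_{<J}$, Algorithm 2 uses $O(1)$ passes and $Z+\tilde O(M)$ bits. With probability $1-o(1)$, it returns $\pi_{<J'}$ for some $J'\ge\min\{J+1,T\}$ such that*
$$|\rho_t-\rho|\le(t-J)\beta\qquad\text{for all }J'\le t\le T.\tag{4}$$

*Proof.* Assume $J<T$. The size of $U$ has mean $M\rho\le10M$ and variance at most $10M$. Hence $|U|\le11M$ with probability $1-o(1)$, and then the initial tree has at most $2nT+1$ nodes.

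We first show that the search returns the shortest prefix of $\pi$ that extends $\sigma$ and lies outside the initial tree. The nodes in Line 3 exist: repeatedly choose a deepest node whose remaining subtree has more than $|\mathcal T|/G$ nodes and cut off that subtree, and finally add the root. Thus there are $O(\log_G(nT))=O(1)$ iterations, and all probes are correct with probability $1-o(1)$.

In each iteration, $\sigma'$ is a prefix of $\pi$ that is longer than all prefixes of $\pi$ probed so far. It is therefore not a removed node. Its parent is in the current tree, so $\sigma'$ lies in the current tree if and only if it lies in the initial one. If it does, it is the root of a component. This proves the claim, and gives $J'\ge J+1$.

Now let $t$ be the last level with $J<t<T$ for which $D:=\rho_t-\rho$ satisfies $|D|>(t-J)\beta$. If there is no such level, (4) holds. Otherwise it suffices to show that $\pi_{<t}$ is listed, since then $J'>t$. The level $t$ does not depend on $U$. The variable $\mathrm{bias}(\pi_{<t},U)$ has mean $D$, and by pairwise independence its variance is at most
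$$\frac1M\Big(T^2\sum_{i\in A(\pi_{<t})}w_i+\rho\Big)=\frac{T\rho_t+\rho}{M}\le\frac{T(20+|D|)}{M}.$$
Since $|D|\ge\beta$, Chebyshev's inequality bounds the probability that it differs from $D$ by more than $|D|/2$ by $84T/(M\beta^2)$. This is $o(1)$ by (2). Outside this event, $\pi_{<t}$ is listed.

The current tree is determined by $\sigma$, $U$, and the earlier values of $\sigma'$, so it need not be stored. The $G+1$ probes use $O(G^2Sd^{h+1}\log m)=O(M)$ bits. ∎

### 5.3 Proof of Lemma 6

The estimate $\hat\rho$ has mean $\rho$ and variance at most $10/M=o(\epsilon^2)$. Thus, with probability $1-o(1)$, we have $|\hat\rho-\rho|\le\epsilon$ and all $h+4$ calls to Extend succeed. We assume this from now on. Then
$$b(\rho-\theta)\ge(j-1)\epsilon,\qquad|\rho-\theta|<(j+2)\epsilon.\tag{5}$$
We check that each return statement gives $V_\theta(u)$.

**Lines 2 and 4.** If $j>T$, then level $T$ is decisive with sign $b$. If $|\sigma|=T$, the algorithm knows every $\rho_t$.

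**Line 5.** Put $J_0=0$ and $a_i=j-1-J_i$. We have $a_0<T=G^h$ and $a_h\ge1$, so $a_{i+1}>a_i/G$ for some $i<h$. By (4) and (5), every level $t\ge J_{i+1}$ satisfies
$$b(\rho_t-\theta)\ge\Big(j-1-\frac{t-J_i}{G}\Big)\epsilon.$$
For $t=J_{i+1}$ we have $t-J_i\le a_i$, so the right-hand side exceeds $(j-1-a_{i+1})\epsilon=t\epsilon$. This level is decisive with sign $b$. For each later $t$, the right-hand side exceeds $-t\epsilon$, so no later level is decisive with sign $-b$. The verdict is $b$.

**Line 6.** Here $J_h\ge j-1$, and each call has lengthened the prefix, so $J_{h+3}\ge j+2$. For every $t\ge J_{h+4}$, (4) and (5) give
$$|\rho_t-\theta|<(j+2)\epsilon+(t-J_{h+3})\epsilon\le t\epsilon.$$
None of these levels is decisive. The last decisive level is therefore among those the algorithm knows.

The bounds on passes and space follow from Lemma 8. ∎

## 6 Close Pairs in Easy Sets

Our lower bounds follow from the next lemma.

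**Lemma 9.** *Fix $\delta\in(0,1)$. Suppose that $\mathcal F\subseteq\{\pm1\}^n\times\{\pm1\}^n$ contains at least half of all pairs, but no pair at distance at most $\delta n$. Then any protocol that decides membership in $\mathcal F$, with error at most $0.01$ on every pair, communicates $\Omega(n^{2/3})$ bits.*

### 6.1 Coupling to a uniform string

A distribution on $\{\pm1\}^I$ has *deficiency $D$* if each point has probability at most $e^D2^{-|I|}$. For $\kappa\in(0,1)$, let $K_0(\cdot\mid x_i)$ be the distribution on $\{\pm1\}$ with mean $(1-\kappa)x_i$.

**Lemma 10.** *Let $x\sim\mu$, where $\mu$ has deficiency $D$ and $|I|\le n$. There are distributions $K_i(\cdot\mid x)$ such that, if the bits $g_i\sim K_i(\cdot\mid x)$ are drawn independently given $x$, then $g$ is uniform and*
$$\sum_i\mathbb E\,\mathrm{KL}\big(K_i(\cdot\mid x)\,\|\,K_0(\cdot\mid x_i)\big)\le\frac{8D}{\kappa},\qquad \sum_i\Pr[g_i\ne x_i]\le\frac{\kappa n}2+\sqrt{2Dn}.$$

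*Proof.* Let $b_i=\mathbb E[x_i\mid x_{<i}]$. The relative entropy of $\mu$ with respect to the uniform distribution is at most $D$. The chain rule and Pinsker's inequality therefore give $\sum_i\mathbb E\,b_i^2\le2D$. Let $K_i(\cdot\mid x)$ have mean
$$a_i=(1-\kappa)\,\frac{x_i-b_i}{1+|b_i|}\in[-1,1].$$
Then $\mathbb E[g_i\mid x_{<i},g_{<i}]=0$, so $g$ is uniform. Moreover, $|a_i-(1-\kappa)x_i|\le2|b_i|$. Relative entropy is at most $\chi^2$-divergence, which here is at most $4b_i^2/(1-(1-\kappa)^2)\le4b_i^2/\kappa$. This gives the first bound. Finally, $\Pr[g_i\ne x_i]\le\kappa/2+\mathbb E|b_i|$, and Cauchy–Schwarz gives the second. ∎

### 6.2 One round

Let $\Pi$ be a protocol as in Lemma 9, with cost $c\ge1$. In this section, $\epsilon=1/(20C_0\sqrt c)$.

A *state* consists of a set $I\subseteq[n]$, fixed values of $x$ and $y$ outside $I$, and distributions $\mu,\nu$ for $x_I,y_I$, such that $\Pr_{\mu\times\nu}[(x,y)\in\mathcal F]\ge1/2$. It has deficiency $D$ if both $\mu$ and $\nu$ do. Its *distance* is the number of coordinates outside $I$ on which $x$ and $y$ differ.

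**Lemma 11.** *Given a state with deficiency $D$ and $\epsilon|I|\ge400$, there is a state with at most $(1-\epsilon/2)|I|$ free coordinates and deficiency*
$$D'=(1+800\epsilon/\kappa)D+c+110,$$
*whose distance is larger by at most $100\epsilon(\kappa n+\sqrt{8Dn})$.*

*Proof.* Apply Lemma 10 to $\mu$ and to $\nu$. Let $R$ contain each element of $I$ independently with probability $\epsilon$. Draw uniform strings $g,g'$ that agree on $R$ and are independent elsewhere. Alice draws $x$ conditionally on $g$ under her coupling, and Bob draws $y$ conditionally on $g'$ under his. They then run $\Pi$.

The strings $g,g'$ are $\epsilon$-correlated. If they were independent, $(x,y)$ would have distribution $\mu\times\nu$. By Theorem 4, $\Pi$ accepts with probability at least $0.49-0.05>0.4$.

Let $\omega=(R,g_R,x_R,y_R)$. Given $\omega$, the inputs are independent, with some distributions $\mu_\omega,\nu_\omega$. Write
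$$K=\prod_{i\in R}K_i(g_i\mid x),\qquad \bar K=\prod_{i\in R}K_0(g_i\mid x_i),$$
and let $P$ be the probability of $(x_R,g_R)$ given $R$. By Bayes' rule,
$$2^{|I\setminus R|}\mu_\omega(x)=\big(2^{|I|}\mu(x)\big)\cdot\frac{K}{\bar K}\cdot\frac{2^{-|R|}\bar K}{P}.\tag{6}$$
The first factor is at most $e^D$. The third has expectation at most $1$, because its numerator is a probability distribution on $(x_R,g_R)$. For the second, Lemma 10 gives $\mathbb E\ln(K/\bar K)\le8\epsilon D/\kappa$. The negative part of this logarithm has expectation at most $\mathbb E[\bar K/K]\le1$, so its positive part has expectation at most $8\epsilon D/\kappa+1$.

Each of the following conditions thus fails with probability at most $0.01$.

- The logarithm of the second factor in (6) is at most $800\epsilon D/\kappa+100$.
- The third factor in (6) is at most $100$.
- The two analogous conditions hold for Bob. We count them separately.
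- $x_R$ and $y_R$ differ in at most $100\epsilon(\kappa n+\sqrt{8Dn})$ places. This follows from Lemma 10, the equality $g_R=g'_R$, and Markov's inequality.
- $|R|\ge\epsilon|I|/2$, by Chebyshev's inequality.
- Given $\omega$ and the coins of $\Pi$, the observed transcript has probability at least $2^{-c}/100$.
- $\Pi$ answers correctly. Here we use that it is correct on *every* pair.

There are eight conditions. Hence we can fix $\omega$, the coins, and an accepting transcript so that all of them hold with conditional probability at least $1-0.08/0.4=0.8$. In particular, this $\omega$ satisfies the conditions on $|R|$ and on the distance.

A transcript defines a rectangle, so $x$ and $y$ are still independent. Conditioning on it increases each point probability by a factor of at most $100\cdot2^c$. By (6), whenever all conditions hold, $x$ and $y$ each have conditional probability at most $\frac12e^{D'}2^{-|I\setminus R|}$.

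Restrict each of the two distributions to the points that satisfy this bound. Each keeps mass at least $0.8$, so the restricted distributions have deficiency $D'$. Their product gives $\mathcal F$ probability at least $0.8$. This is the required state on $I\setminus R$. ∎

### 6.3 Proof of Lemma 9

Let $\kappa=\delta^2/1600$, and suppose that $c\le\zeta n^{2/3}$ for a small constant $\zeta=\zeta(\delta)$. Start with $I=[n]$ and uniform distributions, and apply Lemma 11 as long as $|I|>\delta n/2$. Its hypothesis $\epsilon|I|\ge400$ holds for large $n$.

Each round removes at least $\epsilon\delta n/4$ coordinates, so there are at most $4/(\epsilon\delta)$ rounds. The deficiency therefore never exceeds
$$\frac4{\epsilon\delta}\,(c+110)\exp\!\Big(\frac{3200}{\kappa\delta}\Big)=O_\delta(c^{3/2}).$$
For small $\zeta$, this is at most $\kappa^2n/8$. Each round then adds at most $200\epsilon\kappa n$ to the distance, for a total of at most $800\kappa n/\delta=\delta n/2$.

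The final state has at most $\delta n/2$ free coordinates, and its support contains a pair in $\mathcal F$. This pair is at distance at most $\delta n$, a contradiction. ∎

## 7 Proof of the Main Result

We now state the result in full.

**Theorem 12 (Full version of Theorem 1).** *Fix $p\ge0$, $\alpha\in(0,1)$, and $\eta>0$. There is an $O(1)$-pass pseudo-deterministic $(1\pm\alpha)$-approximation of $F_p$ on turnstile streams with the following space complexity. Its canonical output depends only on the frequency vector.*

| Value of $p$ | Space in bits |
|---|---|
| $p\in\{0,2\}$ | $O(n^{3/4+\eta})$ |
| $p\in(0,2)$ | $\tilde O(n^{1-\min\{p,1\}/60})$ |
| $p\in(2,\infty)$ | $\tilde O(n^{1-1/(30p)})$ |

*Conversely, every $r$-pass pseudo-deterministic $(1\pm\alpha)$-approximation uses $\Omega(n^{2/3}/r)$ bits, even on streams of length $O(n)$ and with free access to a random string. If $p\ne1$ and $\alpha$ is small enough in terms of $p$, the lower bound also holds for insertion-only streams.*

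**Implementation notes.** The algorithm aborts if it would exceed its space or pass bound, which happens only when a subroutine fails. We assume $\alpha\le1/10$ and obtain relative error $6\alpha$. Rescaling $\alpha$ gives the statement.

*Proof.* Let $h$, $d$, and $M$ satisfy (1); we choose them below. We first estimate $F_p(v)/\tau$ additively, for a given power of two $\tau\ge1$ with $F_p(v)\le9\tau$.

**The sparse part.** Call $i$ *heavy* if $|v_i|^p>\tau/M$. There are at most $9M$ heavy coordinates. By Theorem 3, we find them and their exact values in two passes. Let $u$ be $v$ with these coordinates set to zero. Ignoring their updates in later passes gives us a stream for $u$.

**The weights.** We choose a $d$-readable $\psi$ whose weights $w_i=\psi(u_i)$ satisfy
$$0\le w_i\le\min\Big\{\frac1M,\ \frac{|u_i|^p}\tau+\frac1n\Big\},\qquad\Big|\sum_iw_i-\frac{F_p(u)}\tau\Big|\le\alpha.\tag{7}$$
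In particular, $\rho\le10$.

For $p=2$, take $\psi(x)=x^2/\tau$ and $d=2$.

For $p=0$, let $\tau\psi(x)$ be the fraction of the first $\lceil9\alpha^{-1}\log_2m\rceil$ primes that do not divide $x$. A nonzero $x\in[-m,m]$ has at most $\log_2m$ prime factors, and $u=0$ if $\tau<M$. Hence (7) holds. For readability we use modulus amplification, as in [Tod91]. For a prime $q$ and $k=1+\log_2n$, the integer polynomial
$$1-\big(1-x^{(q-1)k}\big)^k$$
is congruent modulo $q^k$ to $0$ if $q$ divides $x$, and to $1$ otherwise. Since $q^k>n$, the first $qk^2$ power sums determine the number of entries not divisible by $q$. Thus $d=\mathrm{polylog}(n)$ suffices.

For other $p$, the function $|z|^p$ is Hölder continuous on $[-1,1]$ with exponent $\min\{p,1\}$. By Jackson's theorem, a polynomial $P$ of degree at most
$$d=O\big((n/M)^{1/\min\{p,1\}}\big)$$
approximates it there within $\alpha M/(3n)$. After an affine adjustment, $P$ maps $[-1,1]$ into $[0,1]$ and has error at most $\alpha M/n$. Then $\psi(x)=P\big(x(M/\tau)^{1/p}\big)/M$ satisfies (7).

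**Implementing Draw.** Generate the first $3\log_2n$ bits of each $\xi_i$ with a pairwise independent hash function. The remaining bits are independent and used only in the analysis. With probability $1-o(1)$, they do not affect $U$, and all $\xi_i$ exceed $n^{-2}$.

By (7), every $i\in U$ satisfies $\xi_i\le2M/n$ or $\xi_i\le2M|u_i|^p/\tau$. Indices of the first kind are known from the hash function, and there are at most $M\log n$ of them with probability $1-o(1)$.

For the second kind, let $u^{(a)}$ be the restriction of $u$ to $\{i:\xi_i\le2^{-a}\}$, for integers $0\le a\le2\log_2n$. By Markov's inequality, with probability $1-o(1)$ all these vectors satisfy $F_p(u^{(a)})\le\tau2^{-a}\log^2n$. An index of the second kind with $\xi_i\in(2^{-a-1},2^{-a}]$ then has
$$|u_i|^p\ge\frac{F_p(u^{(a)})}{4M\log^2n},$$
so Theorem 3 lists it. A second pass reads all candidates and determines $U$. The space used is $Z=\tilde O(Z_p(M))$.

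**The canonical output.** Apply Lemma 6 to each $\theta\in\alpha\mathbb Z\cap[0,11]$. Let $\theta^*$ be the largest one with verdict $1$, or $0$ if there is none. Then $|\theta^*-\rho|\le2\alpha$. Hence
$$E_\tau=\theta^*+\frac1\tau\sum_{i\text{ heavy}}|v_i|^p$$
is a function of $v$ and $\tau$ that is within $3\alpha$ of $F_p(v)/\tau$.

If $v=0$, the canonical output is $0$. Otherwise, let $\tau^*$ be the least power of two $\tau\ge1$ with $F_p(v)\le9\tau$ and $E_\tau\le2$. The canonical output is $\tau^*E_{\tau^*}$. Every $\tau\ge F_p(v)$ qualifies, and every qualifying $\tau$ has $F_p(v)\le2.3\tau$. Thus
$$F_p(v)/2.3\le\tau^*\le2F_p(v),$$
and the output has error at most $3\alpha\tau^*\le6\alpha F_p(v)$.

To find it, compute $\hat F$ by Theorem 3, which also detects $v=0$. Then compute $E_\tau$ for the $O(1)$ powers of two $\tau\ge1$ in $[\hat F/9,2\hat F]$. All of them satisfy $F_p(v)\le9\tau$, and $\tau^*$ is among them. The algorithm therefore returns the canonical output with probability $1-o(1)$.

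**Space complexity analysis.** We use $O(1)$ passes and $\tilde O(Z_p(M))$ bits. For $p\in\{0,2\}$, take $h\ge3$ with $1/(2h)<\eta$. Then (1) holds for some $M=\tilde O(n^{3/4+1/(2h)})$.

For other $p$, take $h=4$ and $M=n^{1-\min\{p,1\}/60}$. Then $d=O(n^{1/60})$, which is less than $n^{1/(4h)}$. The left-hand side of (1) is $\tilde O(n^{39/40})$, which is less than $M$. This gives the table.

**The lower bound.** Alice and Bob hold $x,y\in\{\pm1\}^n$. Alice inserts each $i$ with $x_i=1$, and Bob then deletes each $i$ with $y_i=1$. For every $p$, the resulting moment is the Hamming distance $\Delta$ between $x$ and $y$.

Let $\mathcal F$ be the set of pairs whose canonical output is at least $(1-\alpha)n/2$. It contains all pairs with $\Delta\ge n/2$, and so at least half of all pairs. It contains no pair with $\Delta\le(1-\alpha)n/4$. An $r$-pass algorithm with $s$ bits, repeated $O(1)$ times, decides membership in $\mathcal F$ with error $0.01$ and $O(rs)$ communication. Lemma 9 gives $rs=\Omega(n^{2/3})$.

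For insertion-only streams, the players insert the items $(i,x_i)$ and $(i,y_i)$ from a universe of size $2n$. The moment is $2^pn+(2-2^p)\Delta$. For $p\ne1$ and small enough $\alpha$, a threshold on the canonical output separates $\Delta\ge n/2$ from $\Delta\le n/4$, and Lemma 9 applies again. ∎

*Proof of Theorem 2.* Let $f$ be a function as in the statement. If $f^{-1}(1)$ contains at least half of all pairs, apply Lemma 9 to it. Otherwise, apply Lemma 9 to $\{(x,y):f(x,-y)=0\}$.

For the upper bound, the players simulate the $F_2$ algorithm on the turnstile stream above, with $\alpha$ small in terms of $\delta$. They compare its canonical output with $n/2$. This defines a total function with the required values and cost. ∎
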